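# Algebraic screening for Riesz gases at high temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Riesz gas in dimension $d\ge2$: identical particles in a uniform neutralizing background, interacting through $|x|^{-s}$ with $d-2<s<d$. For every small fixed inverse temperature $\beta$, we prove that the truncated pair correlation is asymptotic to
$$-\kappa_{d,s}\,\beta^{-1}|x|^{-(2d-s)},$$
with an explicit constant and a polynomially smaller error, uniform in the volume. This is the algebraic screening law predicted in the physics literature, notably by Alastuey and Martin. It includes the law $-1/(4\pi^2\beta|x|^3)$ for classical electrons in a plane.

The proof uses no cluster expansion. We reveal the particles at random times until the hidden ones form a dilute gas, solve the loop equations of that gas by a maximum principle, and transport the result back along a Riccati equation.

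## 1 Introduction

### 1.1 Setting of the problem

Let $0<s<d$ and $a:=d-s$. On $\mathbb R^d$, the function $|x|^{-s}$ is the kernel of $c_{d,s}(-\Delta)^{-a/2}$, where $c_{d,s}:=2^a\pi^{d/2}\Gamma(a/2)/\Gamma(s/2)$. On the torus $\mathbb T=\mathbb R^d/L\mathbb Z^d$, we let $g_L$ be the kernel of $c_{d,s}\Lambda^{-1}$, where
$$\Lambda:=(-\Delta)^{a/2}+L^{-a}.$$
The term $L^{-a}$ gives the zero mode a weight comparable to that of the lowest nonzero modes, and $g_L(x)\to|x|^{-s}$ as $L\to\infty$. There is no cutoff at short distance.

The *Riesz gas* in a background of density one is the point process on $\mathbb T$ with grand canonical partition function
$$\mathcal Z_L:=\sum_{N\ge0}\frac1{N!}\int_{\mathbb T^N}\exp\Big(-\beta\sum_{i<j}g_L(x_i-x_j)+\beta N\int_{\mathbb T}g_L\Big)\,dx_1\cdots dx_N .$$
We write $\rho_L$ for its density and $\rho_L^T(x):=\rho^{(2)}_L(0,x)-\rho_L^2$ for its truncated pair correlation.

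Debye–Hückel theory predicts that the structure factor behaves like $|k|^a/(\beta c_{d,s})$ as $k\to0$. In the Coulomb case $a=2$ this function is smooth, which is compatible with exponential decay. For $a<2$ it is singular, and one expects the tail of $\rho_L^T$ to be the Fourier transform of the singularity. The behavior at $k=0$ does not imply this by itself, since it leaves room for slowly decaying oscillations. Our goal is to prove the pointwise statement.

### 1.2 Assumptions

**Assumptions 1.1.**

1. $d\ge2$ and $d-2<s<d$, so that $0<a<2$.
2. $0<\beta\le\beta_0$, for a small constant $\beta_0(d,s)$.
3. $L\ge L_0$, for a large constant $L_0(d,s,\beta)$.

The first assumption gives a maximum principle, because
$$\Lambda v(x)=\mathrm{p.v.}\int_{\mathbb T}J_L(x-z)\big(v(x)-v(z)\big)dz+L^{-a}v(x),\qquad J_L(x):=\sum_{n\in\mathbb Z^d}\frac{c_{d,s}\,\kappa_{d,s}}{|x+Ln|^{d+a}},$$
where
$$\kappa_{d,s}:=\frac{a\sin(\pi a/2)\,\Gamma(s/2)\,\Gamma(d-s/2)}{2\pi^{d+1}} .$$
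The second is needed for the variance bound of Proposition 2.3. The third says that the torus is larger than the screening length $\beta^{-1/a}$. The temperature is fixed and does not scale with $L$.

### 1.3 Main results

**Theorem 1.2 (Algebraic screening).** *Under Assumptions 1.1, there are $\delta(d,s)>0$ and $C(d,s,\beta)$ such that, for all $x\in\mathbb T$ with $|x|\ge1$,*
$$\boxed{\ \Big|\rho_L^T(x)+\frac{\kappa_{d,s}}{\beta}\sum_{n\in\mathbb Z^d}\frac1{|x+Ln|^{2d-s}}\Big|\le\frac{C}{|x|^{2d-s+\delta}}.\ }$$

The functions $\rho^T_L$ are uniformly bounded by Lemmas 2.1 and 2.4, so they have weak limit points as $L\to\infty$. The estimate passes to the limit.

**Corollary 1.3 (Infinite volume).** *Every such limit point satisfies*
$$\boxed{\ \rho^T(x)=-\frac{\kappa_{d,s}}{\beta\,|x|^{2d-s}}\Big(1+O\big(|x|^{-\delta}\big)\Big).\ }$$
*In particular, $\rho^T(x)\sim-1/(4\pi^2\beta|x|^3)$ when $d=2$ and $s=1$.*

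The amplitude is exact at each $\beta\le\beta_0$. It has no higher-order corrections in $\beta$.

### 1.4 Connection with the literature and motivations

**The prediction.** Alastuey and Martin [AM] obtained the exponent $2d-s$ from the equilibrium hierarchy under clustering hypotheses; see also [Mar]. Charges confined to a plane are discussed in [Jan, FJT]. We refer to [Lew] for a mathematical survey of Riesz gases.

**The Coulomb case.** Exponential screening at weak coupling was proved by Brydges and Federbush [BF] and, for jellium, by Imbrie [Imb], through cluster expansions of the sine-Gordon representation. Boursier and Leblé [BL] recently proved exponential decay of correlations for the planar one-component plasma at high temperature.

**The Riesz case.** In dimension one, Boursier [Bou] proved decay with exponent $2-s$ for the correlations between gaps, at all temperatures. That proof uses the convexity of the energy on ordered configurations. In higher dimension there is a large deviation principle [LS], and there are local laws and fluctuation results [PS]. To our knowledge, no pointwise decay of correlations was known for $d\ge2$ and $d-2<s<d$.

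### 1.5 Outline of the proof

**A priori bounds.** We bound the density and the variance of linear statistics in the presence of arbitrary additional positive charges. The density bound is a fractional version of Thoma's maximum principle for the Coulomb gas [Tho]. The variance bound is a trickle-down argument in the sense of [Opp, ALO, CE, AKV]. It uses that the Mayer function is almost positive definite. Exact positive definiteness is known to give a spectral gap [KKO].

**Loop equations for the dilute gas.** To study distance $R$, we reveal all particles except a fraction $R^{-\theta}$. The coupling of the hidden gas is then a negative power of $R$. Kirkwood's charging formula [Kir] gives a hierarchy of equations for this gas. We close it in finitely many steps, by combining an a priori bound with an estimate on the inverse of the linearized operator. This is how loop equations are closed for $\beta$-ensembles, in [BG13] at fixed temperature and in [DG] at high temperature.

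**Return to the original gas.** The conditional covariance solves a Riccati equation. We run it backwards for a time $\theta\log R$, which costs only a small power of $R$.

**Extraction of the amplitude.** We add a tiny random background near the two points, chosen to cancel the leading term for the dilute gas. The cancellation survives the backward flow and identifies the leading term for the original gas.

### 1.6 Notations and conventions

- $|x|$ is the distance to $0$ in $\mathbb T$, and $\langle x\rangle:=1+|x|$. If $B$ is a ball, $\frac12B$ is the concentric ball of half the radius. The pairing of functions and measures is $\langle\cdot,\cdot\rangle$.
- We set $b:=\beta c_{d,s}\le1$ and $\phi:=\beta g_L$, so that $\hat\phi(k)=b/(|k|^a+L^{-a})$. The Mayer function is $f:=1-e^{-\phi}$.
- $p_t$ is the kernel of $e^{-t\Lambda}$, and $p_t^x:=p_t(\cdot-x)$. We split $\phi=\phi_\tau^<+\phi_\tau^>$, where $\phi_\tau^<:=b\int_0^\tau p_t\,dt$ and $\phi_\tau^>:=p_\tau*\phi$. The kernel bounds of Lemma A.1 are used throughout.
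- A configuration is a point measure $\eta$. Its potential is $\psi:=\phi*\eta$, and $\psi(\sigma):=\langle\sigma,\psi\rangle$.
- $\|\sigma\|_*:=\langle\sigma,\phi*\sigma\rangle^{1/2}+\|\sigma\|_\infty$.
- The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $d,s,\beta$ and on auxiliary parameters such as $K,n,p,\theta$, but not on $L$. An exponent $C$ in $\lambda^C$ depends only on $d$ and $s$.

**Outline of the paper.** Section 2 contains the a priori bounds. Section 3 treats the dilute gas and Section 4 the backward flow. Theorem 1.2 is proved in Section 5. Three elementary lemmas are collected in Appendix A.

## 2 A priori bounds

For a bounded activity $w\ge0$, let $\mathbb P_w$ be the point process with weights $\frac1{N!}\prod_iw(x_i)\prod_{i<j}e^{-\phi(x_i-x_j)}$. With $r_w:=we^{-\psi}$, the definition gives the Georgii–Nguyen–Zessin formula
$$\mathbb E_w\sum_{x\in\eta}G(x,\eta-\delta_x)=\int\mathbb E_w\big[r_w(x)G(x,\eta)\big]dx. \tag{2.1}$$
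The density is $\rho_w=\mathbb E_wr_w$. The pair correlation is $\rho_w(x)\rho_w(y)(1+h_w(x,y))$, where
$$1+h_w(x,y):=e^{-\phi(x-y)}\frac{\mathbb E_we^{-\psi(x)-\psi(y)}}{\mathbb E_we^{-\psi(x)}\,\mathbb E_we^{-\psi(y)}} .$$
Thus $\mathrm{Var}_w\langle v,\eta\rangle=\langle v,S_wv\rangle$ for the operator $S_w:=\rho_w+\rho_wh_w\rho_w$.

Adding an external charge $\sigma$ changes $w$ into $w[\sigma]:=we^{-\phi*\sigma}$. In particular, $\rho_{w[\delta_y]}=\rho_w(1+h_w(\cdot,y))$.

Let $\mathcal W$ be the set of activities $\exp(\phi*(2-\nu))$ with $\nu$ a finite positive measure. Let $\mathcal W'$ be the subset where $\nu\ge\frac12dx$. Both sets are stable under adding positive charge, and hence under multiplication by $e^{-t}$ for $t\ge0$.

The Riesz gas has activity $w_\circ:=\exp(\phi*1)\in\mathcal W'$. Jensen's inequality gives $\rho_L\ge\exp(bL^a(1-\rho_L))$, so $\rho_L\ge1$.

### 2.1 Density bound

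**Lemma 2.1.** *There are constants $C,C_j$, independent of $\beta$ and $L$, such that for all $w\in\mathcal W$ and $j\ge1$,*
$$r_w\le C(1+p_1*r_w),\qquad \rho_w\le C,\qquad \mathbb E_wr_w^j\le C_j\,\rho_w .$$

*Proof.* We have $\log r_w-p_\tau*\log r_w=\phi^<_\tau*(2-\nu-\eta)\le2b\tau-\phi_\tau^<*\eta$. Since $p_\tau$ has mass at most one, Jensen's inequality gives
$$r_w\,e^{\phi^<_\tau*\eta}\le e^{2b\tau}\exp(p_\tau*\log r_w)\le e^{2b\tau}(1+p_\tau*r_w). \tag{2.2}$$
The choice $\tau=1$ proves the first bound.

Now take $\tau=1/b$ and $\ell=\tau^{1/a}$. Let $B$ maximize $n:=\int_B\rho_w$ among balls of radius $\ell$. Then $p_\tau*\rho_w\le Cn\ell^{-d}$, and $\phi^<_\tau\ge c\ell^{-d}$ on $B(0,2\ell)$. We integrate the expectation of (2.2) over $B$ and use (2.1) and convexity:
$$ne^{c\ell^{-d}(n-1)}\le\mathbb E_w\big[\eta(B)e^{c\ell^{-d}(\eta(B)-1)}\big]\le C(\ell^d+n).$$
Hence $n\le C\ell^d$, and (2.2) gives $\rho_w\le C$.

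Tilting $\mathbb P_w$ by $r_w(x)^i$ produces the activity $w^{(i)}:=w[i\delta_x]$. Therefore
$$\mathbb E_wr_w(x)^j=\rho_w(x)\prod_{i=1}^{j-1}\mathbb E_{w^{(i)}}r_w(x).$$
The first inequality in (2.2) gives $r_w(x)\le Ce^{i\phi_1^>(0)}(1+p_1*r_{w^{(i)}}(x))$. Each factor is thus bounded, by the density bound for $w^{(i)}$. ∎

### 2.2 Revealing the particles

Give each particle an independent exponential clock of rate one, and reveal the particle when its clock rings. Let $\xi_t$ be the configuration revealed by time $t$, and let $\mathbb E_t$ be the conditional expectation given the history up to $t$. Conditionally, the hidden particles have law $\mathbb P_{w_t}$ with $w_t:=e^{-t}w[\xi_t]$. We set
$$D_t:=\rho_{w_t},\qquad h_t:=h_{w_t},\qquad M_t:=e^tD_t=\mathbb E_tr_w .$$

**Lemma 2.2 (Riccati equation).** *For all $x,y$, the process*
$$M_t(x)M_t(y)h_t(x,y)+\int_0^tM_u(x)M_u(y)\int h_u(x,z)D_u(z)h_u(z,y)\,dz\,du$$
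*is a martingale. The same holds for a finite mixture of laws $\mathbb P_w$, with $D_t$ and $h_t$ defined from the conditional correlation functions of the hidden particles.*

*Proof.* Both $M_t(x)=\mathbb E_tr_w(x)$ and
$$M_t(x)M_t(y)\big(1+h_t(x,y)\big)=e^{-\phi(x-y)}\mathbb E_t[r_w(x)r_w(y)]$$
are martingales, also when $w$ is random and unobserved. A particle is revealed at $z$ at rate $D_t(z)dz$, and $M_t(x)$ then jumps by $M_t(x)h_t(x,z)$. So the time integral is the predictable covariation of $M(x)$ and $M(y)$. ∎

### 2.3 Variance bound

**Proposition 2.3.** *There is $\epsilon_0=C b^{d/s}$ such that the operator $G:=f*{}+\epsilon_0$ satisfies $G\ge\frac12\phi*{}$. Moreover, for all $w\in\mathcal W$,*
$$\boxed{\ S_w\le2\rho_w\quad\text{and}\quad S_w\le G^{-1}.\ }$$
*In particular, $\mathrm{Var}_w\,\psi(\sigma)\le2\langle\sigma,\phi*\sigma\rangle$.*

*Proof.* For the first claim, apply Lemma A.2 with $\tau=Cb^{a/s}$ and $C$ large, and use $|f-(1-e^{-\phi_\tau^>})|\le\phi_\tau^<$.

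**A scalar supersolution.** Put $m_j:=e^{-jt}\mathbb E_tr_w^j$ and $\tilde D:=m_1+\epsilon_0m_2+3\epsilon_0^2m_3$. Lemma 2.1, applied to $w_t$, gives $m_j\le C_jm_1$. Also $m_2^2\le m_1m_3$. For small $\beta$ we therefore have $\tilde D\le2D$ and
$$\frac{\tilde D^2}{D}\le m_1+2\epsilon_0m_2+6\epsilon_0^2m_3+2\epsilon_0^2m_3+18C_3\epsilon_0^4m_3\le m_1+2\epsilon_0m_2+9\epsilon_0^2m_3 .$$
The right side is minus the drift of $\tilde D$.

**An operator supersolution.** Let $\Gamma:=\tilde D(1+G\tilde D)^{-1}$, so that
$$\langle v,\Gamma v\rangle=\inf_\sigma\Big\{\int\tilde D\,(v-G\sigma)^2+\langle\sigma,G\sigma\rangle\Big\}.$$
This formula shows that $\Gamma\le\tilde D$, that $\Gamma\le G^{-1}$, and that $\Gamma$ is concave in $\tilde D$. At the minimizer, $v-G\sigma=\tilde D^{-1}\Gamma v$. The drift of $\Gamma$ is thus at most $-\Gamma D^{-1}\Gamma$. By Lemma 2.2, the drift of $S:=S_{w_t}$ equals $-SD^{-1}S$.

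**Comparison.** In this step the constants may depend on $L$. Let $X:=\Gamma-S$ and $Y:=\frac12D^{-1}(\Gamma+S)$. The drift of $X$ is at most $-XY-Y^*X$. If $\dot v_t=Y_tv_t$, then $\langle v_t,X_tv_t\rangle$ is a supermartingale.

Since $\|w_t\|_\infty=O(e^{-t})$, we have $Y_t=1+O(e^{-t})$, and so $\|v_t\|=O(e^t)$. We also have $h_t=-f+O(e^{-t})$ and $\Gamma=\tilde D-DGD+O(e^{-3t})$. Hence
$$X_t=\epsilon_0(m_2-D^2)+O(e^{-3t})\ge-O(e^{-3t}).$$
It follows that $\langle v_0,X_0v_0\rangle\ge-O(e^{-t})$. Letting $t\to\infty$ gives $S_w\le\Gamma_0$. ∎

### 2.4 Effect of an external charge

**Lemma 2.4.** *Let $w\in\mathcal W'$, and let $\|\cdot\|_p$ be the norm of $L^p(\mathbb P_w)$, $p<\infty$.*

1. *We have $\|\phi*\sigma\|_\infty+\|\psi(\sigma)-\mathbb E_w\psi(\sigma)\|_p\lesssim\|\sigma\|_*$. For $j\ge1$,*
$$\big|\partial_q^j\,\mathbb E_{w[q\sigma]}X\big|_{q=0}\lesssim\|X-\mathbb E_wX\|_2\,\|\sigma\|_*^j .$$
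2. *We have $\|e^{-\psi(x)}\|_p\asymp e^{-\mathbb E_w\psi(x)}$, $|h_w|\lesssim1$ and $\int h_w(x,z)^2\rho_w(z)dz\lesssim1$.*
3. *If $\sigma=\sigma_0+\sum_{j\le n}\alpha_j\delta_{x_j}$ with $\|\sigma_0\|_*\le1/8$ and $\alpha_j\in[0,1]$, then $\rho_{w[\sigma]}\asymp e^{-\phi*\sigma}\rho_w$.*

*Proof.* The bound on $\phi*\sigma$ follows from $\phi=\phi_1^<+\phi_1^>$ and Cauchy–Schwarz. If $\sigma\ge0$ or $\|\sigma\|_\infty\le\frac12$, then $w[q\sigma]\in\mathcal W$ for $q\in[0,1]$. Integrating the variance bound twice in $q$ gives
$$\mathbb E_we^{-\psi(\sigma)}\le\exp\big(-\mathbb E_w\psi(\sigma)+\langle\sigma,\phi*\sigma\rangle\big). \tag{2.3}$$
This implies the moment bound in part 1. Up to sign, the derivatives are joint cumulants of $X$ and $\psi(\sigma)$, so Hölder's inequality bounds them.

For part 2, note that $\psi(x)\ge\psi(p_1^x)$, and that the difference has bounded mean by Lemma 2.1. Applying (2.3) to a multiple of $p_1^x$ gives the upper bound on $\|e^{-\psi(x)}\|_p$. The lower bound is Jensen's inequality. The bound on $h_w$ follows. Finally,
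$$\int h_w(x,z)v(z)\rho_w(z)dz=\frac{\mathrm{Cov}_w(e^{-\psi(x)},\langle v,\eta\rangle)}{\mathbb E_we^{-\psi(x)}}\lesssim\Big(\int v^2\rho_w\Big)^{1/2}.$$

For part 3, write
$$\rho_{w[\sigma]}(x)=w[\sigma](x)\,\frac{\mathbb E_we^{-\psi(x)-\psi(\sigma)}}{\mathbb E_we^{-\psi(\sigma)}}.$$
By (2.3), part 2, Hölder and Jensen, each expectation is comparable to the exponential of the mean of its exponent. ∎

## 3 Loop equations for the dilute gas

In this section $\lambda$ is large and $\lambda^2\le L^a$. We set
$$\tau:=\lambda^{1/2},\qquad Q:=\tau^{s/(4a)},\qquad \phi^<:=\phi^<_\tau .$$
Then $\|p_\tau\|_*\lesssim Q^{-2}$.

### 3.1 Dilute activities

An activity $w\in\mathcal W'$ is *dilute in a ball* $B$ if $\rho_w\le\lambda^{-3/4}$ and $p_\tau*\rho_w\ge\lambda^{-9/8}$ on $B$.

**Lemma 3.1.** *Let $w\in\mathcal W'$ with $\rho_w\gtrsim1$, let $\lambda=e^t$, and let $B$ be a ball of radius $\lambda^K$. With probability $1-O(\lambda^{-K})$, every $w_t[\sigma]\in\mathcal W'$ with $\|\sigma\|_*\le1/8$ is dilute in $B$.*

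*Proof.* By Lemma 2.1, $M_t\lesssim1+p_1*M_t$, and all moments of $p_1*M_t(x)$ are bounded.

Next, $p_\tau*\log M_t\ge\mathbb E_t[p_\tau*\log r_w]$. By Lemma 2.4, the right side has mean at least $-O(1)$ and fluctuations $O(Q^{-2})$ in every $L^p$. By Jensen's inequality, $p_\tau*M_t(x)\gtrsim1$ except with probability $O(\lambda^{-p})$, for every $p$.

Both convolutions of $M_t$ change by a bounded factor under a unit shift. A union bound therefore gives $D_t\le\lambda^{-7/8}$ and $p_\tau*D_t\gtrsim\lambda^{-1}$ throughout $B$. We conclude by Lemma 2.4(3). ∎

Let $\Sigma_n(E)$ be the set of sums of at most $n$ charges of the form
$$q\,p_\tau^x+\alpha\,\delta_x,\qquad x\in E,\quad q\in[0,Q],\quad \alpha\in[0,1].$$
For fixed $w$ we abbreviate $\rho_\sigma:=\rho_{w[\sigma]}$, and similarly for other quantities. If $w$ is dilute in a large ball $B$ and $\sigma\in\Sigma_n(\frac12B)$, then
$$\rho_\sigma\lesssim\lambda^{-3/4},\qquad p_\tau*\rho_\sigma\gtrsim\lambda^{-9/8}\qquad\text{on }B. \tag{3.1}$$
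Indeed, Lemma 2.4(3) gives $\rho_\sigma\lesssim\rho_w$ everywhere, and $\rho_\sigma\gtrsim\rho_w$ outside the unit balls around the atoms. These balls contribute only $O(\tau^{-d/a}\lambda^{-3/4})=O(\lambda^{-5/4})$ to $p_\tau*\rho_w$.

### 3.2 The equations

For a bounded function $\chi$, the response of the density to an additional background $\chi$ is
$$A_w(x):=\partial_\zeta\log\rho_{w[-\zeta\chi]}(x)\big|_{\zeta=0}=\big\langle\phi*\chi,\ \delta_x+\rho_wh_w(\cdot,x)\big\rangle. \tag{3.2}$$
We consider two sources, a point $y$ and the function $\chi$:
$$\begin{aligned}
F^y(\sigma)&:=\rho_\sigma(y)/\rho_w(y),& H^y_\sigma&:=F^y(\sigma)\,h_\sigma(\cdot,y),& c^y_\sigma&:=F^y(\sigma)\delta_y+\rho_\sigma H^y_\sigma,\\
F^\chi(\sigma)&:=-\langle\phi*\chi,\rho_\sigma+\sigma\rangle,& H^\chi_\sigma&:=-A_\sigma,& c^\chi_\sigma&:=\chi+\rho_\sigma H^\chi_\sigma .
\end{aligned}$$
The factor $w(y)$ is cancelled in the ratio defining $F^y$. In each case $c_\sigma$ is the source together with its screening cloud. We set $V_\sigma:=\phi*c_\sigma$ and $U_\sigma:=p_\tau*V_\sigma$. Given $x$, we write
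$$\sigma_q:=\sigma+q\,p_\tau^x,\qquad \sigma^\alpha:=\sigma+(1-\alpha)p_\tau^x+\alpha\delta_x .$$

**Lemma 3.2 (Loop equations).** *For either source and $\sigma\in\Sigma_n(\mathbb T)$,*
$$\Lambda U_\sigma=b\,p_\tau*c_\sigma,\qquad H_\sigma(x)=-\int_0^1U_{\sigma_q}(x)\,dq-\int_0^1\phi^<*c_{\sigma^\alpha}(x)\,d\alpha, \tag{3.3}$$
*with $x\ne y$ for the point source. Let $m=1$ for the point source and $m=\|\chi\|_*$ for the other. Then, for $j\ge1$ and $q\in[0,Q]$,*
$$|H_\sigma|+|U_\sigma|\lesssim m,\qquad|\partial_q^jF(\sigma_q)|\lesssim m\,Q^{-2j}. \tag{3.4}$$

*Proof.* The first equation follows from $\Lambda\phi=b\,\delta_0$.

The derivative of $\rho_\sigma$ in the direction $\mu$ is $-S_\sigma(\phi*\mu)$. In both cases it follows that the derivative of $F$ in the direction $\mu$ is $-\langle\mu,V_\sigma\rangle$. In both cases also $F(\sigma+\delta_x)-F(\sigma)=H_\sigma(x)$. Integrating along $\sigma_q$ and then along $\sigma^\alpha$ gives the second equation.

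The bounds follow from Lemma 2.4, since $U_{\sigma_q}(x)=-\partial_qF(\sigma_q)$ and $\|p_\tau\|_*\lesssim Q^{-2}$. ∎

Lemma A.3, with $j$ large, has the following consequence. If $|\gamma^{(j)}|\lesssim\lambda^KQ^{-2j}$ on $[0,Q]$ for all $j\ge1$, then for every $K'$,
$$\sup_{[0,Q]}|\gamma'|\lesssim Q^{-1}\sup_{[0,Q]}|\gamma|+\lambda^{-K'}. \tag{3.5}$$

### 3.3 Control on the linearized operator

To leading order, (3.3) says that $H=-U$ and that $U$ solves an equation for the operator $\Lambda+b\rho$. The next statement inverts this operator on the whole hierarchy. Let
$$k:=(1+\lambda^2\Lambda)^{-1}p_{\lambda^2}=\int_0^\infty e^{-u}p_{\lambda^2(1+u)}\,du .$$
Then
$$k(x)\asymp\lambda^2(\lambda^{2/a}+|x|)^{-d-a},\qquad \Lambda k\ge-\lambda^{-2}k,\qquad p_t*k\le e^{t/\lambda^2}k. \tag{3.6}$$

**Proposition 3.3.** *Let $w$ be dilute in a ball $B$ of radius $\ell\in[\lambda^{3/a},\lambda^K]$. Let $m\ge\lambda^{-K}$, and let $\mathsf e=k*\mu$ for a positive measure $\mu$. Let $u_\sigma,v_\sigma$ be functions vanishing outside $B$, with $v_\sigma$ smooth inside $B$. Assume that, for all $n$ and all $\sigma\in\Sigma_n(\frac12B)$, we have $|u_\sigma|+|v_\sigma|\lesssim m$, and that for $x\in\frac12B$:*

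- *(a) $u_\sigma(x)=-\int_0^1v_{\sigma_q}(x)\,dq-\int_0^1\phi^<*(\rho_{\sigma^\alpha}u_{\sigma^\alpha})(x)\,d\alpha+O(\mathsf e(x))$;*
- *(b) $\Lambda v_\sigma(x)=b\,p_\tau*(\rho_\sigma u_\sigma)(x)+O(\mathsf e(x))$;*
- *(c) $|\partial_q^jv_{\sigma_q}(x)|\lesssim\lambda^KQ^{-2j}$ for $j\ge1$ and $q\in[0,Q]$.*

*Then, on $\frac14B$,*
$$\boxed{\ |u_\sigma|+|v_\sigma|\lesssim\lambda^2\big(\mathsf e+m\ell^{-a}\big).\ }$$

*Proof.* We use the barrier
$$W:=k*\big(\lambda^2\mu+m\mathbf 1_{(\frac13B)^c}+m\ell^{-a}\big).$$
It satisfies $W\ge\lambda^2\mathsf e$ and $W\gtrsim m\ell^{-a}$ everywhere, and $W\gtrsim m$ outside $\frac12B$. On $\frac14B$ we have $W\lesssim\lambda^2(\mathsf e+m\ell^{-a})$.

Let $\mathsf M_n$ be the supremum of $(|u_\sigma|+|v_\sigma|)/W$ over $\mathbb T$ and over $\sigma\in\Sigma_n(\frac12B)$. A priori, $\mathsf M_n\lesssim\lambda^{aK}$. We claim that
$$\mathsf M_n\lesssim1+\epsilon\,\mathsf M_{n+1},\qquad\epsilon:=Q^{-1}+\lambda^{-1/4}. \tag{3.7}$$
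Since $\epsilon$ is at most a negative power of $\lambda$, finitely many iterations then give $\mathsf M_n\lesssim1$.

By (3.6), $\phi^<*W\lesssim\tau W$. Hence (a), (c), (3.1) and (3.5) give
$$|u_\sigma+v_\sigma|\lesssim(1+\epsilon\,\mathsf M_{n+1})W \tag{3.8}$$
on $\frac12B$. Outside $\frac12B$ this bound is trivial.

It remains to bound $M:=\sup|v_\sigma|/W$. We may assume that the supremum is attained at some $x\in\frac12B$, since otherwise $M\lesssim1$. After changing signs we may assume $v_\sigma(x)>0$. The function $g:=MW-v_\sigma$ is nonnegative and vanishes at $x$, so
$$\Lambda v_\sigma(x)\ge-M\lambda^{-2}W(x)+\int J_L(x-z)g(z)\,dz .$$
Put $I:=p_\tau*(\mathbf 1_B\rho_\sigma W)(x)$. We insert $u_\sigma=-MW+g+(u_\sigma+v_\sigma)$ into (b), and get
$$\Lambda v_\sigma(x)\le-bMI+b\,p_\tau*(\mathbf 1_B\rho_\sigma g)(x)+O\big((1+\epsilon\,\mathsf M_{n+1})I+\mathsf e(x)\big).$$
For $z\in B$ we have $b\,p_\tau(x-z)\rho_\sigma(z)\lesssim\lambda^{-1/4}J_L(x-z)$. So the $g$ term in the second inequality is smaller than the one in the first. Therefore
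$$M\big(bI-\lambda^{-2}W(x)\big)\lesssim(1+\epsilon\,\mathsf M_{n+1})I+\lambda^{-2}W(x).$$
Now $W\gtrsim W(x)$ on $B(x,\lambda^{2/a})\subset B$, and the mass of $p_\tau^x$ outside this ball is $O(\lambda^{-3/2})$. By (3.1) and Lemma 2.1, $I\gtrsim\lambda^{-9/8}W(x)$. Thus $M\lesssim1+\epsilon\,\mathsf M_{n+1}$. Together with (3.8), this proves (3.7). ∎

### 3.4 Decay of correlations

**Proposition 3.4.** *For every $K$ there is $K'$ with the following property. Let $w$ be dilute in $B(0,\lambda^{K'})$, and put $E:=B(0,\lambda^K)$. For $x,y\in E$ and $\sigma\in\Sigma_n(E)$,*
$$|H^y_\sigma(x)|+|U^y_\sigma(x)|+\big|V^y_\sigma(x)-F^y(\sigma)\phi^<(x-y)\big|\lesssim\lambda^C\langle x-y\rangle^{-d-a}.$$
*If $|\chi|\le1$ and $\|\chi\|_*\le\lambda^K$, then also $|H_\sigma^\chi|+|U_\sigma^\chi|\lesssim\lambda^C$ on $E$.*

*Proof.* Apply Proposition 3.3 with $B=B(0,\ell)$, $\ell=\lambda^{K'}$, $m=\lambda^K$, $u_\sigma=\mathbf 1_BH_\sigma$ and $v_\sigma=\mathbf 1_BU_\sigma$. By (3.4), truncating to $B$ produces errors $O(\lambda m\ell^{-a})$ in (3.3).

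The source $\chi$ produces errors $O(\tau)$. The point source produces errors $O(\min\{1,\lambda|x-y|^{-d-a}\})$, which is $O(\lambda^Ck(x-y))$. In (a), the minimum with $1$ is allowed because the other terms are bounded.

For $K'$ large, this gives the bounds on $H$ and $U$. The bound on $V=U+\phi^<*c$ follows from the bound on $H$ with a larger $K$, and from (3.4) beyond that range. ∎

### 3.5 The leading term

Fix $y\in\mathbb T$ with $R:=|y|$ large, and a smooth function $\chi_*$ with $\mathbf 1_{B(0,1)}\le\chi_*\le\mathbf 1_{B(0,2)}$. From now on,
$$\ell:=R^{1/(10d)},\qquad\chi_z:=\chi_*\big((\cdot-z)/\ell\big),\qquad\chi:=\chi_0+\chi_y. \tag{3.9}$$
Then $\|\chi\|_*^2\lesssim\ell^{d+a}\le R^{1/5}$.

**Proposition 3.5.** *Assume that $\lambda^{3/a}\le\ell$ and $R\le\lambda^K$, and that $w$ is dilute in $B(0,\lambda^{K'})$ with $K'=K'(K)$ large. For $|x|\le\ell/4$ and $|y'-y|\le\ell/4$,*
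$$\boxed{\ h_w(x,y')=-\frac{J_L(y)}b\,A_w(x)A_w(y')+O\big(\lambda^CR^{-d-a}\ell^{-a}\big).\ }$$

*Proof.* Write $B:=B(0,\ell)$, $\mathcal E:=\lambda^CR^{-d-a}\ell^{-a}$ and $\varkappa:=J_L(y)A_w(y')/b$. We use Proposition 3.4 on a ball so large that, by (3.4), its complement is negligible in all the integrals below.

Let $\sigma\in\Sigma_n(\frac12B)$, $x\in\frac12B$ and $t\le\tau$. We claim that
$$p_t*(\mathbf 1_{B^c}c^{y'}_\sigma)(x)=O(\mathcal E),\qquad\int_{B^c}J_L(x-z)U^{y'}_\sigma(z)\,dz=b\varkappa+O(\mathcal E). \tag{3.10}$$
In both integrals, replacing $\mathbf 1_{B^c}$ by $\chi_y$ costs at most
$$\lambda^C\int_{|z|,|z-y|\ge\ell}|z|^{-d-a}|z-y|^{-d-a}dz\lesssim\mathcal E .$$
Replacing the kernels by $p_t(y)$ and $J_L(y)$ then costs $O(\lambda^C\ell R^{-d-a-1})=O(\mathcal E)$. So it suffices to show that
$$\langle\chi_y,c_\sigma^{y'}\rangle=O(\lambda^C\ell^{-a}),\qquad\langle\chi_y,U^{y'}_\sigma\rangle=A_w(y')+O(\lambda^C\ell^{-a}).$$

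The first quantity equals $b^{-1}\langle\Lambda\chi_y,V_\sigma^{y'}\rangle$, and $|\Lambda\chi_y(z)|\lesssim\ell^{-a}\langle(z-y)/\ell\rangle^{-d-a}$. This proves the first estimate.

For $\sigma=0$, the second estimate follows from the identities
$$\langle\chi_y,U_0^{y'}\rangle=\langle p_\tau*\chi_y,V_0^{y'}\rangle,\qquad p_\tau*\chi_y-\chi_y=-\int_0^\tau p_t*\Lambda\chi_y\,dt,\qquad A_w(y')=\langle\chi,V_0^{y'}\rangle .$$
For general $\sigma$ and $z\in\operatorname{supp}\chi_y$, set $\gamma(q):=F^{y'}(\sigma+qp_\tau^z)-F^{y'}(qp_\tau^z)$. We switch on the charges of $\sigma$ one at a time. They are centered at distance of order $R$ from $y'$, so Proposition 3.4 gives $|\gamma|\lesssim\lambda^CR^{-d-a}$ on $[0,Q]$. By (3.5),
$$|U_\sigma^{y'}(z)-U_0^{y'}(z)|=|\gamma'(0)|\lesssim\lambda^CR^{-d-a}.$$
Since $\ell^dR^{-d-a}\le\ell^{-a}$, the claim (3.10) follows.

For the source $\chi$, which equals $1$ on $B$, Proposition 3.4 gives
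$$p_t*\big(c^\chi_\sigma-\mathbf 1_B\rho_\sigma H^\chi_\sigma\big)(x)=1+O(\lambda^C\ell^{-a}),\qquad\int_{B^c}J_L(x-z)\big(1+|U^\chi_\sigma(z)|\big)dz\lesssim\lambda^C\ell^{-a}. \tag{3.11}$$
Now set
$$u_\sigma:=\mathbf 1_B\big(H^{y'}_\sigma-\varkappa H^\chi_\sigma\big),\qquad v_\sigma:=\mathbf 1_B\big(U^{y'}_\sigma-\varkappa U^\chi_\sigma-b\tau\varkappa\big).$$
By (3.3), (3.10) and (3.11), these functions satisfy (a) and (b) with $\mathsf e=\mathcal E$. In (b), the term $b\varkappa$ from (3.10) cancels the contribution $-b\varkappa$ of the source $\chi$. In (a), the contribution $b\tau\varkappa$ of that source cancels the constant in $v_\sigma$.

Proposition 3.3 applies with $m=\lambda^CR^{-d-a}$. It gives $u_0=h_w(\cdot,y')+\varkappa A_w=O(\mathcal E)$ on $\frac14B$. ∎

## 4 Control on the Riccati flow

To keep track of pointwise values, we work on $\mathcal H:=L^2(\mathbb T,dx+\delta_0+\delta_y)$. Let $\Pi$ be the projection that removes the two atoms. Let $P_t$ be the operator with kernel $\sqrt{D_t(x)}\,h_t(x,x')\sqrt{D_t(x')}$. For $w\in\mathcal W'$, Proposition 2.3 and Lemma 2.4(2) give
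$$\|P_t\|\le C_1,\qquad\mathbb E_tM_u(x)^2\le C_1M_t(x)^2\quad(t\le u). \tag{4.1}$$

Put $\mathcal T_{t,u}X:=\mathbb E_t[\mathsf mX\mathsf m]$, where $\mathsf m:=(M_u/M_t)^{1/2}$. Lemma 2.2 reads
$$P_t=e^{T-t}\,\mathcal T_{t,T}P_T+\int_t^Te^{u-t}\,\mathcal T_{t,u}(P_u\Pi P_u)\,du. \tag{4.2}$$
The map $\mathcal T_{t,u}$ commutes with multiplication by indicator functions. By (4.1), $\mathbb E_t\|\mathsf mv\|^4\le C_1\|v\|^4$. Hölder's inequality then gives
$$\|\mathcal T_{t,u}X\|^2\le C_1\,\mathbb E_t\|X\|^2. \tag{4.3}$$
In this section, multiplicative constants denoted by $C$ do not depend on $\theta$.

### 4.1 A rough bound at all scales

**Lemma 4.1.** *Let $w\in\mathcal W'$ with $\rho_w\gtrsim1$. There is $C_0(d,s)$ such that, for $t\ge0$ and $r\ge1$,*
$$\big(\mathbb E\|\mathbf 1_{B(0,r)}P_t\mathbf 1_{B(0,2r)^c}\|^2\big)^{1/2}\lesssim e^{C_0t}r^{-a/2}.$$

*Proof.* For dyadic $r\ge1$, let $\varphi_t(r)$ be the supremum of $(\mathbb E\|\mathbf 1_EP_t\mathbf 1_{E'}\|^2)^{1/2}$ over sets with $\operatorname{dist}(E,E')\ge r$ and $\operatorname{diam}(E\cup E')\le10r$. Fix $\theta>0$ and put $T_r:=\theta\log r$. We bound the operator norm by the Hilbert–Schmidt norm. Lemma 3.1 and Proposition 3.4 then give
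$$\varphi_t(r)\lesssim e^{C_0t}r^{-a}\qquad\text{for }t\ge T_r, \tag{4.4}$$
with $C_0$ independent of $\theta$. If $e^{2t}>L^a$, or if $t$ is bounded, (4.4) already follows from (4.1).

Every point is at distance at least $r/2$ from $E$ or from $E'$. We split the integration variable in $\mathbf 1_EP_u\Pi P_u\mathbf 1_{E'}$ accordingly and bound one factor by $C_1$. In the other factor, we cut $E$ or $E'$ into boundedly many pieces of diameter at most $r/2$, and cut the distant set into dyadic shells. For $r\ge2$ and $t\le T_r$, (4.2) and (4.3) give
$$\varphi_t(r)\le Ce^{T_r-t}\varphi_{T_r}(r)+C\int_t^{T_r}e^{u-t}\sum_{j\ge-1}\varphi_u(2^jr)\,du .$$

Let $\mu>1$ and $\Phi:=\sup\{e^{\mu t}r^{a/2}\varphi_t(r):r\ge1,\ t\le T_{2r}\}$. This is finite because the torus is bounded. If $(\mu+C_0)\theta\le a/2$, the last two displays give
$$\Phi\le O(1)+\frac{C}{\mu-1}\,\Phi .$$
We choose $\mu$ large and then $\theta$ small, so that $\Phi\lesssim1$. With (4.4), this gives $\varphi_t(r)\lesssim e^{C_0t}r^{-a/2}$ for all $t$. Summing over shells concludes the proof. ∎

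### 4.2 Propagation of pointwise bounds

Let $R=|y|$ and $\varepsilon:=R^{-d-a-1}$. For a parameter $\ell\ge1$, set
$$\omega(x,x'):=\min\Big\{1,\Big(\frac{1+|x|+|x'-y|}{\ell}\Big)^{a/2}\Big\}.$$

**Proposition 4.2.** *Consider a law $\mathbb P_w$, or a finite mixture of such laws, with activities in $\mathcal W'$ and satisfying (4.1). Given $C_0,\delta>0$, the following holds for every small enough $\theta>0$ and all large $R$, with $T:=\theta\log R$. Assume that, for some $R_1\ge2R$:*

- *(i) with probability at least $1-\varepsilon^2$, for all $x,x'\in B(0,RR_1)$,*
$$|h_T(x,x')|\le e^{C_0T}\omega(x,x')\langle x-x'\rangle^{-d-a};$$
- *(ii) $\mathbb E\|\mathbf 1_{B(0,r)}P_t\mathbf 1_{B(0,2r)^c}\|^4\le\varepsilon^2$ for all $t\le T$ and $r\ge R_1$.*

*Then*
$$\boxed{\ |P_0(0,y)|\le R^\delta\big(\ell^{-a/2}R^{-d-a}+\varepsilon\big).\ }$$

*Proof.* Let $n:=\lceil\delta'\log R\rceil$, with $\delta'$ small in terms of $\delta$. For $0\le j\le n$, take nested dyadic partitions of $\mathbb T$ into cubes of side $l_j=2^{-j}l_0$, where $l_0\in[4^n,2\cdot4^n)$.

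For cubes $E,E'$ of level $j$, let $\mathsf d(E,E')$ be the sup-distance between their centers, in units of $l_j$. Let $\omega(E,E'):=\sup_{E\times E'}\omega$. Let $\mathcal K_j$ be the convex set of operators $Y$ such that
$$\|\mathbf 1_EY\mathbf 1_{E'}\|\le\omega(E,E')\,\mathsf d(E,E')^{-d-a}\qquad\text{whenever }\mathsf d(E,E')\ge2 .$$

**Stability under squaring.** We claim that if $\|X\|\le C_1$ and $\mathsf M\le1$, then in operator norm
$$\operatorname{dist}(X\Pi X,\ C\mathsf M\mathcal K_j)\le C\operatorname{dist}(X,\ \mathsf M\mathcal K_{j+1}). \tag{4.5}$$
Take $Y\in\mathsf M\mathcal K_{j+1}$ and replace its blocks with $\mathsf d\le1$ by those of $X$. This multiplies $\|X-Y\|$ by at most $1+3^d$. Every block of $Y$ now has norm at most $C(1+\mathsf d)^{-d-a}$. Hence $\|Y\|\le C$ and $\|X\Pi X-Y\Pi Y\|\le C\|X-Y\|$.

Let $E,E'$ be cubes of level $j+1$ with $\mathsf d(E,E')\ge3$. We expand $\mathbf 1_EY\Pi Y\mathbf 1_{E'}$ over intermediate cubes $E''$. If $E''$ is at least as close to $E$ as to $E'$, then
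$$\mathsf d(E'',E')\ge\max\{2,\tfrac12\mathsf d(E,E')\},\qquad\omega(E'',E')\le C\omega(E,E')\big(1+\mathsf d(E,E'')\big)^{a/2}.$$
These cubes contribute at most
$$C\mathsf M\,\omega(E,E')\,\mathsf d(E,E')^{-d-a}\sum_{E''}\big(1+\mathsf d(E,E'')\big)^{-d-a/2},$$
and the sum is bounded. The other cubes are treated in the same way. Two cubes of level $j$ with $\mathsf d\ge2$ have children at distance $\mathsf d\ge3$. So $Y\Pi Y\in C\mathsf M\mathcal K_j$, which proves (4.5).

**Iteration.** Let $B_j:=B(0,2^jR_1)$. For a large constant $\mu$, set
$$\mathsf M(t):=2^{-an}e^{(C_0+1)T+\mu(T-t)},\qquad\Delta_t(j):=\Big(\mathbb E\operatorname{dist}\big(\mathbf 1_{B_j}P_t\mathbf 1_{B_j},\ \mathsf M(t)\mathcal K_j\big)^2\Big)^{1/2}.$$
For small $\theta$ we have $\mathsf M(0)\le1$. We use three facts.

- On the event in (i), $\mathbf 1_{B_j}P_T\mathbf 1_{B_j}\in Ce^{-T}\mathsf M(T)\mathcal K_j$, because $l_j\ge2^n$.
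- By (ii), restricting the integration variable in $\mathbf 1_{B_j}P_u\Pi P_u\mathbf 1_{B_j}$ to $B_{j+1}$ costs at most $\varepsilon$ in $L^2$.
- By (4.3), $\mathcal T_{t,u}$ sends random elements of $\mathcal K_j$ into $C\mathcal K_j$.

For $\mu$ and $R$ large,
$$Ce^{-t}\mathsf M(T)+C\int_t^Te^{u-t}\mathsf M(u)\,du\le\mathsf M(t).$$
So (4.2), (4.3) and (4.5) give, for $j<n$,
$$e^t\Delta_t(j)\le Ce^T\varepsilon+C\int_t^Te^u\Delta_u(j+1)\,du .$$
Since $\Delta_t(n)\le C_1$, iterating gives
$$\Delta_0(0)\le Ce^{CT}\varepsilon+Ce^T\frac{(CT)^n}{n!}.$$
For small $\theta$ we have $(CT)^n/n!\le(eC\theta/\delta')^n\le\varepsilon$.

Finally, we look at the block formed by the level $0$ cubes containing $0$ and $y$. It gives
$$|P_0(0,y)|\le C\,l_0^{\,d+3a/2}\,\ell^{-a/2}R^{-d-a}+Ce^{CT}\varepsilon .$$
For $\delta'$ and $\theta$ small, this is the claimed bound. ∎

## 5 Proof of Theorem 1.2

### 5.1 An almost sharp upper bound

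**Proposition 5.1.** *Let $w\in\mathcal W'$ with $\rho_w\gtrsim1$. For every $\delta>0$ and $y\in\mathbb T$, we have $|h_w(0,y)|\lesssim\langle y\rangle^{-d-a+\delta}$.*

*Proof.* Apply Proposition 4.2 with $\ell=1$ and with $R_1$ a large power of $R$. Hypothesis (ii) follows from Lemma 4.1 and (4.1). Hypothesis (i) follows from Lemma 3.1 and Proposition 3.4 with $\lambda=R^\theta$, because the exponent $C$ in that proposition does not depend on $K$. ∎

### 5.2 The sum rule

Let $\hat S$ be the symbol of $S_{w_\circ}$. The next lemma is a quantitative Stillinger–Lovett sum rule.

**Lemma 5.2.** *For all $k$, we have $|\hat S(k)\hat\phi(k)-1|\lesssim(|k|+L^{-1})^{as/d}$.*

*Proof.* Let $v(x)=e^{ik\cdot x}$ and $Y:=\langle v,\eta-r_{w_\circ}\rangle$. By (2.1), $Y$ is centered, and
$$\mathbb E\big[Y\langle\bar v,\eta\rangle\big]=\rho_LL^d,\qquad\mathbb E|Y|^2=L^d\big(\rho_L+\rho_L^2\hat N(k)\big),\qquad N:=(1+h_{w_\circ})(e^\phi-1).$$
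Proposition 2.3 and Cauchy–Schwarz then give
$$\hat f\le1/\hat S\le\rho_L^{-1}+\hat N .$$
The function $N$ is bounded, by Lemma 2.4(2). The function $h_{w_\circ}$ is bounded in $L^1$, by Proposition 5.1. So for $\tau\ge1$, the function $N-(e^{\phi_\tau^>}-1)$ has $L^1$ norm $O(\tau)$. The same holds for $f-(1-e^{-\phi^>_\tau})$. Lemma A.2 yields
$$1/\hat S=\hat\phi\,\big(1+O(\tau^{-s/a})\big)+O(\tau).$$
When $\hat\phi$ is large, take $\tau=\hat\phi^{a/d}$. Otherwise use $0\le\hat S\hat\phi\le2$. ∎

By (3.2), $\rho_LA_{w_\circ}=S_{w_\circ}(\phi*\chi)$. With $\chi$ as in (3.9), Fourier inversion gives
$$\rho_LA_{w_\circ}(x)=\chi(x)+O(\ell^{-as/d}). \tag{5.1}$$

### 5.3 Cancellation of the tail

It suffices to prove the theorem at a point $y$ with $R=|y|$ large. Take $\ell$ and $\chi$ from (3.9), and set
$$\zeta:=\big(J_L(y)/b\big)^{1/2},\qquad w^\pm:=w_\circ[\mp\zeta\chi],\qquad\mathbb P:=\tfrac12\big(\mathbb P_{w^+}+\mathbb P_{w^-}\big).$$
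Then $\zeta^2\asymp R^{-d-a}$ and $\zeta\|\chi\|_*^2\lesssim R^{-1/2}$.

We reveal the particles under $\mathbb P$, without observing the sign. Let $\pi_\pm(t)$ be the conditional probabilities of the two signs. Then $D_t=\pi_+D_t^++\pi_-D_t^-$. With $\gamma_\pm:=D_t^\pm/D_t$ and $\gamma:=\gamma_+-\gamma_-$,
$$h_t(x,x')=\sum_\pm\pi_\pm\,\gamma_\pm(x)\gamma_\pm(x')\,h_t^\pm(x,x')+\pi_+\pi_-\,\gamma(x)\gamma(x'). \tag{5.2}$$
By Lemma 2.4, the first two derivatives of the logarithm of the density with respect to the amplitude of $\chi$ are $O(\|\chi\|_*)$ and $O(\|\chi\|_*^2)$. Hence, for either sign,
$$\gamma_\pm=1+O(R^{-1/2}),\qquad\gamma=2\zeta\big(A_{w_t^\pm}+O(R^{-1/2})\big). \tag{5.3}$$
We now check the hypotheses of Proposition 4.2 for $\mathbb P$.

**Hypotheses (4.1) and (ii).** The quantity $\langle v,D^+_t-D^-_t\rangle$ is the integral, over the amplitude of $\chi$, of the covariance of $\langle v,\eta\rangle$ and $\psi(\chi)$. By Proposition 2.3, it is $O(\zeta\|\chi\|_*\|v\|_{L^2(D_t)})$. Also $|\gamma|\lesssim\zeta\|\chi\|_*$ pointwise.

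So the last term of (5.2) contributes to $P_t$ an operator of norm $O(\zeta^2\|\chi\|_*^2)=o(\varepsilon^{1/2})$. The other terms are controlled by (4.1) and Lemma 4.1 for $w^\pm$, since
$$\mathbb E[\pi_\pm X]=\tfrac12\mathbb E_{w^\pm}X$$
for every function $X$ of the revealed particles. This gives $\|P_t\|\le C$, and it gives (ii) when $R_1$ is a large power of $R$. Finally, $\mathbb E_tM_u^2\le C\sum_\pm\pi_\pm(M_t^\pm)^2\le CM_t^2$.

**Hypothesis (i).** We have $\pi_+-\pi_-=\mathbb E_T\tanh Z$, where
$$Z:=\tfrac12\log\frac{d\mathbb P_{w^+}}{d\mathbb P_{w^-}}=\zeta\big(\psi(\chi)-\mathbb E_{w'}\psi(\chi)\big)$$
for some intermediate activity $w'$. By Lemma 2.4, $\|Z\|_p\lesssim\zeta\|\chi\|_*$ for all $p$.

Let $\lambda=e^T$, with $\theta$ so small that $\lambda^{3/a}\le\ell$. By the last bound and Lemma 3.1, the following holds with probability at least $1-\varepsilon^2$. We have $4\pi_+\pi_-=1+O(R^{-1/2})$, and all activities between $w_T^-$ and $w_T^+$ are dilute in the ball required by Propositions 3.4 and 3.5.

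On this event, Proposition 3.4 bounds $h_T^\pm$ on $B(0,RR_1)$. It also gives $|\gamma|\lesssim\zeta\lambda^C$ there, and
$$|\gamma(x)|\lesssim\zeta\lambda^C\ell^d|x|^{-d-a}\qquad\text{for }2R\le|x|\le RR_1 .$$
Treating $|x-x'|\le4R$ and $|x-x'|>4R$ separately, we obtain $|h_T(x,x')|\lesssim\lambda^C\langle x-x'\rangle^{-d-a}$.

Suppose now that $|x|\le\ell/4$ and $|x'-y|\le\ell/4$. Then (5.2), (5.3) and Proposition 3.5 give
$$\begin{aligned}h_T(x,x')&=\sum_\pm\pi_\pm\Big[h_T^\pm(x,x')+\zeta^2A_{w_T^\pm}(x)A_{w_T^\pm}(x')\Big]+O\big(\lambda^CR^{-d-a-1/2}\big)\\&=O\big(\lambda^CR^{-d-a}\ell^{-a}\big).\end{aligned}$$
We have $\omega\ge\ell^{-a/2}$ for these pairs and $\omega\gtrsim1$ for all others. So (i) holds.

**Conclusion.** Let $\rho^T_q(0,y)$ be the truncated pair correlation for the activity $w_\circ[-q\chi]$. Proposition 4.2 gives, for every $\delta>0$,
$$\tfrac12\big(\rho^T_\zeta+\rho^T_{-\zeta}\big)(0,y)+\tfrac14(\rho_{w^+}-\rho_{w^-})(0)\,(\rho_{w^+}-\rho_{w^-})(y)=O\big(R^{-d-a+\delta}\ell^{-a/2}\big). \tag{5.4}$$
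By (5.1) and Lemma 2.4, the second term equals $\zeta^2\big(1+O(\ell^{-as/d})\big)$.

For the first term, let $|q|\le R^{-1/5}$. Then $\|q\chi\|_*\le1/8$, so Lemma 2.4(3) and Proposition 5.1 give $|\rho_q^T(0,y)|\lesssim R^{-d-a+1/5}$. By Lemma 2.4, $|\partial_q^j\rho^T_q(0,y)|\lesssim R^{j/10}$. Lemma A.3, with $j$ large, gives $|\partial_q\rho^T_q(0,y)|\lesssim R^{-d-a+2/5}$. Since $\zeta\lesssim R^{-1}$,
$$\rho^T_{\pm\zeta}(0,y)=\rho_L^T(y)+O(R^{-d-a-1/2}).$$

Recall that $\ell=R^{1/(10d)}$, and take $\delta=a/(40d)$ in (5.4). We obtain
$$\rho^T_L(y)=-\frac{J_L(y)}{b}+O\big(R^{-d-a-\delta_0}\big),\qquad\delta_0:=\min\Big\{\frac a{40d},\frac{as}{10d^2}\Big\}.$$
Since $d+a=2d-s$ and $b=\beta c_{d,s}$, this is Theorem 1.2. ∎

## 6 Conclusion and open questions

Theorem 1.2 gives the exponent and the amplitude of the decay of pair correlations for all $d-2<s<d$ at high temperature. We have worked in the periodic grand canonical ensemble. We have not treated other ensembles, nor the uniqueness of the infinite-volume limit.

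For $s<d-2$, the same law is expected unless $d-s$ is an even integer, but the maximum principles of Sections 2 and 3 are no longer available. The essential use of small $\beta$ is in Proposition 2.3. It would be interesting to know whether a variance bound of that kind holds throughout the fluid phase.

## Appendix A. Lemmas and technical results

**Lemma A.1 (Kernel bounds).** *With constants depending only on $d$ and $s$,*
$$p_t(x)\le Ct(t^{1/a}+|x|)^{-d-a},\qquad|\nabla p_t(x)|\le Ct|x|^{-d-a-1},$$
*and the first bound has a matching lower bound for $t\le2L^a$. Consequently,*
$$\phi(x)\le Cb|x|^{-s},\quad\phi^>_\tau\le Cb\tau^{-s/a},\quad\|\phi_\tau^<\|_1\le b\tau,\quad\phi^<_\tau(x)\le Cb\tau^2|x|^{-d-a}.$$

*Proof.* The kernel $q_t$ of $e^{-t(-\Delta)^{a/2}}$ on $\mathbb R^d$ satisfies $q_t(x)\asymp t(t^{1/a}+|x|)^{-d-a}$ by [BG60]. It satisfies $|\nabla q_t(x)|\le Ct(t^{1/a}+|x|)^{-d-a-1}$ by [BJ]. Sum these bounds in the formula $p_t(x)=e^{-tL^{-a}}\sum_nq_t(x+Ln)$, and then integrate in $t$. ∎

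**Lemma A.2 (Mayer function).** *If $\kappa:=\phi^>_\tau(0)\le1$, then the functions $f_\pm:=\pm(e^{\pm\phi_\tau^>}-1)$ satisfy*
$$|\hat f_\pm-\hat\phi|\le C\kappa\,\hat\phi+b\tau .$$

*Proof.* The Fourier coefficients of $\phi^>_\tau$ lie between $0$ and $\hat\phi$, and differ from $\hat\phi$ by at most $b\tau$.

The $k$-th coefficient of $(\phi_\tau^>)^n$ is a sum over $k_1+\dots+k_n=k$. In each term some $k_i$ has $|k_i|\ge|k|/n$, and the corresponding factor is at most $n^a\hat\phi(k)$. Summing over the other variables bounds the coefficient by $n^{1+a}\kappa^{n-1}\hat\phi(k)$. It remains to sum the exponential series. ∎

**Lemma A.3 (Landau–Kolmogorov inequality).** *If $\gamma$ is of class $C^j$ on an interval of length $Q$, then*
$$\sup|\gamma'|\le C_j\big(Q^{-1}\sup|\gamma|+Q^{j-1}\sup|\gamma^{(j)}|\big).$$

*Proof.* Rescale to $Q=1$, subtract the Taylor polynomial of degree $j-1$, and use the equivalence of norms on polynomials of that degree. ∎

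## References

- [AKV] N. Anari, F. Koehler, T.-D. Vuong, *Trickle-down in localization schemes and applications*, STOC 2024.
- [ALO] D. Abdolazimi, K. Liu, S. Oveis Gharan, *A matrix trickle-down theorem on simplicial complexes and applications to sampling colorings*, FOCS 2021.
- [AM] A. Alastuey, Ph. A. Martin, *Decay of correlations in classical fluids with long-range forces*, J. Stat. Phys. 39 (1985).
- [BF] D. Brydges, P. Federbush, *Debye screening*, Comm. Math. Phys. 73 (1980).
- [BG13] G. Borot, A. Guionnet, *Asymptotic expansion of β matrix models in the one-cut regime*, Comm. Math. Phys. 317 (2013).
- [BG60] R. M. Blumenthal, R. K. Getoor, *Some theorems on stable processes*, Trans. Amer. Math. Soc. 95 (1960).
- [BJ] K. Bogdan, T. Jakubowski, *Estimates of heat kernel of fractional Laplacian perturbed by gradient operators*, Comm. Math. Phys. 271 (2007).
- [BL] J. Boursier, T. Leblé, *Existence of a fluid phase for the two-dimensional one-component plasma*, arXiv:2611.17174.
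- [Bou] J. Boursier, *Decay of correlations and thermodynamic limit for the circular Riesz gas*, arXiv:2209.00396.
- [CE] Y. Chen, R. Eldan, *Localization schemes: a framework for proving mixing bounds for Markov chains*, FOCS 2022.
- [DG] C. Dworaczek Guera, *Asymptotics of the partition function for β-ensembles at high temperature*, arXiv preprint (2024).
- [FJT] P. J. Forrester, B. Jancovici, G. Téllez, *Universality in some classical Coulomb systems of restricted dimension*, J. Stat. Phys. 84 (1996).
- [Imb] J. Z. Imbrie, *Debye screening for jellium and other Coulomb systems*, Comm. Math. Phys. 87 (1983).
- [Jan] B. Jancovici, *Classical Coulomb systems: screening and correlations revisited*, J. Stat. Phys. 80 (1995).
- [Kir] J. G. Kirkwood, *Statistical mechanics of fluid mixtures*, J. Chem. Phys. 3 (1935).
- [KKO] Yu. Kondratiev, T. Kuna, N. Ohlerich, *Spectral gap for Glauber type dynamics for a special class of potentials*, Electron. J. Probab. 18 (2013).
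- [Lew] M. Lewin, *Coulomb and Riesz gases: the known and the unknown*, J. Math. Phys. 63 (2022).
- [LS] T. Leblé, S. Serfaty, *Large deviation principle for empirical fields of log and Riesz gases*, Invent. Math. 210 (2017).
- [Mar] Ph. A. Martin, *Sum rules in charged fluids*, Rev. Mod. Phys. 60 (1988).
- [Opp] I. Oppenheim, *Local spectral expansion approach to high dimensional expanders, part I*, Discrete Comput. Geom. 59 (2018).
- [PS] L. Peilen, S. Serfaty, *Local laws and fluctuations for super-Coulombic Riesz gases*, preprint.
- [Tho] E. Thoma, *A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits*, arXiv preprint (2025).
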